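\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\begin{document}
\title{Classification of type II blow-up rates of radial\\
supercritical heat equations, including the resonant\\
and Joseph--Lundgren exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative radial solutions of $\partial_tu-\Delta u=u^p$ in $\R^N$ or
in a ball, with $N\ge11$ and $p\ge p_{JL}$. Matano and Mizoguchi classified the
type II blow-up rates when $p>p_{JL}$ and the rescaled linearization at the
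singular steady state has no zero eigenvalue.

We remove both restrictions and impose no further condition on the initial data.
Every type II solution follows one rate from an explicit list, and in $\R^N$
every rate in the list is attained. If the $k$-th eigenvalue vanishes, the
corresponding rate changes its form in the dimension $N=8k^2-6k+2$, where it
contains a log-log factor.
\end{abstract}

\section{Introduction}
Let $\Omega$ be $\R^N$ or a ball centered at the origin, and consider
\begin{equation}\label{eq}
\partial_tu-\Delta u=u^p\ \text{ in }\Omega\times(0,T),\qquad
u=0\ \text{ on }\partial\Omega\times(0,T),\qquad u(\cdot,0)=u_0,
\end{equation}
where $T<\infty$ is the maximal existence time. Our standing assumptions are
\begin{equation}\label{as}
N\ge11,\quad p\ge p_{JL}:=1+\frac{4}{N-4-2\sqrt{N-1}},\quad
0\le u_0\in L^\infty(\Omega)\text{ is radial.}
\end{equation}
The blow-up is of \emph{type II} if $(T-t)^{1/(p-1)}\norm{u(t)}_\infty$ is
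unbounded. Our goal is to find all possible rates of type II blow-up.

Write $r=|x|$, $m:=2/(p-1)$ and $A:=m(N-2-m)$. The singular steady state is
$V:=A^{1/(p-1)}r^{-m}$. We denote by $\Phi_\alpha$ the radial steady state in
$\R^N$ with $\Phi_\alpha(0)=\alpha$, and put $\Phi:=\Phi_1$. Set
\[
\gamma:=\tfrac12\Big(N-2-\sqrt{(N-2)^2-4pA}\Big),\qquad
n:=N-2\gamma,\qquad\beta:=\gamma-m.
\]
It is standard that $\beta>2$ and $n\ge2$, with $n=2$ exactly when $p=p_{JL}$.
In the variables
\[
y:=r/\sqrt{T-t},\qquad s:=-\log(T-t),
\]
the linearization at $V$ has the radial eigenvalues $\lambda_k:=k-\beta/2$,
$k=0,1,\dots$. We call $p$ \emph{resonant} if one of them vanishes.

\subsection{Nonresonant case}
For $p>p_{JL}$ and $\lambda_k>0$, Herrero and Vel\'azquez \cite{HV} constructed
solutions with
\begin{equation}\label{HV}
\norm{u(t)}_\infty\simeq(T-t)^{-mk/\beta}.
\end{equation}
See also \cite{Miz04,Col,MuS}. The converse is due to Matano \cite{Mat} and
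Mizoguchi \cite{Miz07,Miz11}, who used the braid group. They showed that a radial
type II solution satisfies \eqref{HV} for some $k$, provided that
\begin{enumerate}
\item[(a)] $p>p_{JL}$ and $p$ is not resonant;
\item[(b)] the data satisfy extra conditions, such as finitely many sign changes
of $u_0-V$ and of $\partial_tu(\cdot,0)$.
\end{enumerate}
Symmetry cannot be dropped: Quittner and Souplet \cite{QS26} recently found
nonradial solutions in $\R^N$ with arbitrarily fast blow-up.

Restriction (a) is not merely technical. Seki constructed solutions with
logarithmically corrected rates for $p=p_{JL}$ \cite{Se18} and for the Lepin
exponent $p_L=1+6/(N-10)$, which is resonant \cite{Se20}. To our knowledge, no
classification has been available at any exponent excluded by (a); see also the
recent account in \cite{HQSW}.

\subsection{Resonant and Joseph--Lundgren exponents}
A computation shows that $\lambda_k=0$ if and only if
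\[
k\ge2,\qquad N\ge(2k-1)^2+1,\qquad
p=p_k:=1+\frac{2(2k-1)}{(k-1)(N-2)-2k^2}.
\]
In this case $n-2=(N-1-(2k-1)^2)/(2k-1)$. Hence $n-2-\beta$ has the sign of
$N-N_k$, where $N_k:=8k^2-6k+2$. Below, $f\sim g$ means $f/g\to1$.

\begin{thm}\label{thm1}
Assume \eqref{as} and let $u$ blow up in type II. Then there are an integer
$k\ge\beta/2$ and a constant $K>0$ such that, as $t\to T$,
\begin{enumerate}
\item[(i)] $\norm{u}_\infty\sim K(T-t)^{-mk/\beta}$ if $p>p_{JL}$ and
$\lambda_k>0$;
\item[(ii)] $\norm{u}_\infty\sim K(T-t)^{-mk/\beta}\,s^{mk/(\beta\lambda_k)}$ if
$p=p_{JL}$ and $\lambda_k>0$;
\item[(iii)] if $p>p_{JL}$ and $\lambda_k=0$, then $K$ depends only on $N,p$ and
\[
\norm{u}_\infty\sim K(T-t)^{-m/2}\times
\begin{cases}
s^{m/(n-2)}&\text{if }N<N_k,\\
(s\log s)^{m/\beta}&\text{if }N=N_k,\\
s^{m/\beta}&\text{if }N>N_k;
\end{cases}
\]
\item[(iv)] $\norm{u}_\infty=(T-t)^{-m/2}\exp\big(m\sqrt{s/\beta}+O(1)\big)$ if
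$p=p_{JL}$ and $\lambda_k=0$.
\end{enumerate}
Moreover, $u(\norm{u}_\infty^{-1/m}x,t)/\norm{u}_\infty-\Phi(|x|)\to0$ uniformly.
\end{thm}

We call $k$ the \emph{index} of $u$. The list cannot be shortened.

\begin{thm}\label{thm2}
Let $N\ge11$, $p\ge p_{JL}$ and $\Omega=\R^N$. For each integer $k\ge\beta/2$,
there is $u_0$ as in \eqref{as} whose solution blows up in type II with index $k$.
\end{thm}

\begin{remark}\,
\begin{enumerate}
\item[(i)] The main new content is the classification for $p=p_{JL}$ and $p=p_k$.
At the other exponents, Theorem \ref{thm1} removes (b) and improves \eqref{HV} to
a limit. In case (iv) we obtain the rate only up to a bounded factor.
\item[(ii)] Theorem \ref{thm2} overlaps with \cite{HV,Se18,Se20}. It appears to
be new for $p=p_k>p_{JL}$ with $k\ge3$. We prove it for all $k$ because it is
used in the proof of Theorem \ref{thm1}.
\end{enumerate}
\end{remark}

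\subsection{Mechanism of the change in blow-up rates}
Our starting point is an idea of Kumagai and Oka \cite{KO}. They studied grow-up
for a forced exponential heat equation at the threshold where the first eigenvalue
at the singular solution vanishes. They pass to the dimension $N-2\gamma$ and
project the nonlinear term onto the neutral eigenfunction. They then justify the
resulting ODE by super- and sub-solutions made of the neutral mode and a
correction. The rate is decided by the convergence or divergence of a cubic
integral.

In our problem, $\psi=y^\beta(1-u/V)$ solves $\psi_s+\cL\psi=-Q$ in dimension $n$,
where $Q\ge0$ is quadratic for small $\psi$. Suppose that $\psi$ is close to
$a(s)e_k$, where $e_k$ is the $k$-th eigenfunction. Then one expects
\[
-(a'+\lambda_ka)\simeq
\begin{cases}
a/|\log a|&\text{if }n=2,\\
a^{1+(n-2)/\beta}&\text{if }0<n-2<\beta,\\
a^2|\log a|&\text{if }n-2=\beta,
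\end{cases}
\]
while for $n-2>\beta$ the leading term is a multiple of $a^2$ given by a cubic
integral of $e_k$. These laws lead to the list in Theorem \ref{thm1}.

Two obstacles are absent in \cite{KO}. First, $e_k$ changes sign, so the
comparison argument can be used only in its first nodal region. Second, $u$ may
exceed $V$ at very small scales, where the nonlinearity is not a perturbation.
We handle the second obstacle in two steps. Since $\psi$ is a sub-solution of the
linear equation and vanishes at $y=0$, the mean value inequality bounds its
negative part by its positive part. This is enough to identify $k$. An energy
argument then shows that $u<V$ near the origin at all late times.

Section 2 collects preliminary estimates. Section 3 treats the outer region.
Section 4 determines the rate of solutions of finite index. Section 5 proves
Theorem \ref{thm2} and shows that the index is always finite.

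\section{Linearization at the singular solution}
\subsection{Change of variables}
Put $\Delta_n:=\partial_r^2+\frac{n-1}{r}\partial_r$ and
\[
z:=1-u/V,\qquad\Psi:=r^\beta z,\qquad f(z):=A\big((1-z)^p-1+pz\big)\quad(z\le1).
\]
Since $\gamma(N-2-\gamma)=pA$, equation \eqref{eq} becomes
\begin{equation}\label{Psi}
\Psi_t=\Delta_n\Psi-r^{\beta-2}f(z).
\end{equation}
It is invariant under $\Psi\mapsto l^{-\beta}\Psi(lr,l^2t)$. The function $f$ is
convex, and $f(z)\sim f_2z^2$ as $z\to0$, with $f_2>0$. On bounded sets,
$f(z)\simeq z^2$ and $|f'(z)|\le C|z|$. The quotient $g(z):=f(z)/z$ is
nondecreasing and locally Lipschitz.

We recall the facts on steady states from \cite{JL,GNW}. The only radial steady
states on $(0,\infty)$ with $0\le u\le CV$ are $0$, $V$ and the $\Phi_\alpha$.
The family $\Phi_\alpha$ increases to $V$ as $\alpha\to\infty$. Set
\[
Z:=1-\Phi/V,\quad S:=r^\beta Z,\quad\omega:=rS'/S,\quad
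S_\mu(r):=\mu^\beta S(r/\mu).
\]
Then $Z$ decreases from $1$ to $0$. For some $h>0$, as $r\to\infty$, we have
$S\to h$ if $n>2$ and $S\sim h\log r$ if $n=2$. The identity
$r^{n-1}S'=\int_0^r\xi^{\beta+n-3}f(Z)\,d\xi$ now gives
\begin{gather}
0\le\omega,\qquad\omega(r)+Z(r)\le C/\log(2+r),\label{om}\\
rS'=h+O(r^{-1}),\quad S=h\log r+O(1)\quad\text{as $r\to\infty$, if }n=2.\label{S2}
\end{gather}

\subsection{The linear operator}
Let $\cL:=-\Delta_n+\frac y2\partial_y-\frac\beta2$ and
$d\varrho:=y^{n-1}e^{-y^2/4}dy$. We write $\norm{\cdot}$ and
$\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(d\varrho)$.
The eigenfunction for $\lambda_k$ is the multiple $e_k$ of the Laguerre polynomial
$L_k^{(n/2-1)}(y^2/4)$ with $e_k(0)=1$. It has $k$ simple positive zeros. The
semigroup $P_\sigma:=e^{-\sigma\cL}$ has, with respect to $d\varrho$, the kernel
\[
K_\sigma(y,y')=\frac{c_ne^{\beta\sigma/2}}{(1-e^{-\sigma})^{n/2}}
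\exp\Big(-\frac{y^2+y'^2}{4(e^\sigma-1)}\Big)\,
\jmath\Big(\frac{e^{\sigma/2}yy'}{2(e^\sigma-1)}\Big),
\]
where $\jmath(x)=\Gamma(\frac n2)(2/x)^{n/2-1}I_{n/2-1}(x)\in[1,e^x]$. We use the
weights
\[
W:=e^{y^2/32},\qquad\Xi:=3W^2-\log y\ge W^2 .
\]
Both belong to $L^2(d\varrho)$. Since $n\ge2$, we have $\cL W\ge-CW$ and
$\cL\Xi\ge-C\Xi$. Thus $P_\sigma W\le CW$ and $P_\sigma\Xi\le C\Xi$ for bounded
$\sigma$. The Cauchy--Schwarz inequality gives
$|P_\sigma v(y)|\le K_{2\sigma}(y,y)^{1/2}\norm v$, whence
\begin{equation}\label{smooth}
|P_\sigma v|\le C\norm v\,e^{y^2/(4e^\sigma+4)}\quad(1\le\sigma\le8).
\end{equation}
For $2\le\sigma\le8$, the right-hand side is at most $C\norm vW$.

\subsection{A priori estimates}
Let $G$ be the heat kernel of $\R^N$. For $x_0\in\Omega$ and $t<t'\le T$, set
\[
\cI(x_0,t';t):=(t'-t)^m\int_\Omega\big(u^2+(t'-t)|\nabla u|^2\big)
G(x-x_0,t'-t)\,dx.
\]
We need four known results.

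\begin{prop}\label{known}
Assume \eqref{as}.
\begin{enumerate}
\item[(i)] (\cite{MM04,MM09})
$u+|\nabla u|^{2/(p+1)}\le C(r^{-m}+(T-t)^{-m/2})$ for $T/2\le t<T$.
\item[(ii)] (\cite{MM09}) If the blow-up is of type II, then $z\to0$ as
$s\to\infty$, locally uniformly in $y\in(0,\infty)$.
\item[(iii)] (\cite{GK87}) For $0<t_0\le t<t'\le T$,
\[
(t'-t)^m\int_\Omega u(x,t)^2G(x-x_0,t'-t)\,dx\le C\,\cI(x_0,t';t_0)^{2/(p+1)}.
\]
\item[(iv)] (\cite{GK89}) There is $\ep_0>0$ with the following property. If
$u\le\ep_0(T-t)^{-m/2}$ in $B_l(x_0)\times[T-l^2,T)$, then $u(x_0,t)\le Cl^{-m}$
for $T-l^2\le t<T$.
\end{enumerate}
\end{prop}

The scale-invariant form (iv) follows, as in \cite{GS}, from the super-solution
$2\ep_0\big(T-t+cl^2(1-|x-x_0|^2/l^2)^2\big)^{-m/2}$ with $c$ and $\ep_0$ small.
Note also that $|x|^{-2m-2}$ is locally integrable in $\R^N$. Until the end of
Section 4, $u$ is a type II solution.

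\begin{lem}\label{local}
There is $R_0>0$ such that
\begin{equation}\label{zb}
|z|+r|z_r|+r^2|z_t|\le C\qquad\text{for }0<r\le2R_0,\quad T-R_0^2\le t<T.
\end{equation}
For each $\delta>0$, we have $z\to0$ as $(r,t)\to(0,T)$ within $\{y\ge\delta\}$.
\end{lem}
\begin{proof}
Let $K$ be large and $\tau:=r^2/K^2$. By Proposition \ref{known} (i), (ii) and
dominated convergence, $\sup_{r/2\le|x_0|\le2r}\cI(x_0,T;T-\tau)$ converges, as
$r\to0$, to the same quantity computed for $V$. This limit tends to $0$ as
$K\to\infty$.

Fix $K$ large. For small $r$, (iii) and the gradient bound in (i) give
$u(x_0,t)\le\ep_0(T-t)^{-m/2}$ for these $x_0$ and all $t\ge T-\tau$. By (iv),
$u(r,t)\le Cr^{-m}$ for $t\ge T-\tau$. For earlier times this bound follows from
(i). Interior estimates then yield \eqref{zb}.

Finally, let $K$ be arbitrary. In $\{\delta\le y\le K\}$ we use (ii). For $y>K$,
\eqref{zb} gives $|z(r,t)-z(r,T-r^2/K^2)|\le CK^{-2}$. This proves the last
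assertion.
\end{proof}

\section{Behavior in the outer region}
In this section we identify the eigenfunction that governs $u$ at the parabolic
scale. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$
on $[2,\infty)$. Define $\psi(y,s):=y^\beta\chi(r/R_0)z(r,t)$. By \eqref{Psi},
\begin{equation}\label{psi}
\psi_s+\cL\psi=-Q+\cE,\qquad Q:=y^{\beta-2}f(z)\mathbf 1_{\{r<R_0\}},\qquad
\psi(0,s)=0.
\end{equation}
The error $\cE$ is supported in $R_0\le r\le2R_0$ and is $O(e^{Cs})$. Hence, for
large $s$,
\begin{equation}\label{Qb}
0\le Q\le C\min\{y^{-2}|\psi|,\ y^{-\beta-2}\psi^2\},\qquad|\cE|\le e^{-3s^2}W.
\end{equation}
Since $|\psi|\le Cy^\beta$, we have $\norm{\psi(s)}\to0$.

\begin{prop}\label{outer}
One of the following holds as $s\to\infty$.
\begin{enumerate}
\item[(a)] (Finite index.) There is $k\ge\beta/2$ such that
$a(s):=\langle\psi,e_k\rangle/\norm{e_k}^2$ is positive. With $\ep:=1/|\log a|$,
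\begin{equation}\label{out}
|\psi|\le CaW,\qquad|\psi-ae_k|\le C\ep a\,\Xi,\qquad
|a(s+\sigma)-e^{-\lambda_k\sigma}a(s)|\le C\ep a
\end{equation}
for $0\le\sigma\le2$. In particular, $|\log a|=O(s)$.
\item[(b)] (Infinite index.) $|\psi|\le C_Ke^{-Ks}W$ for every $K$.
\end{enumerate}
\end{prop}

The proof rests on two lemmata. Put
$M(s):=e^{-s^2}+\max_{s-4\le s'\le s}\norm{\psi(s')}$.

\begin{lem}\label{point}
For large $s$ and $s'\in[s,s+2]$, we have $|\psi(\cdot,s')|\le CM(s)W$.
\end{lem}
\begin{proof}
Write $M=M(s)$. Let $v$ solve $v_s+\cL v=|\cE|$ with $v(s-4)=|\psi(s-4)|$. By
\eqref{smooth} and \eqref{Qb}, $0\le v\le CM$ on $[0,2]\times[s-3,s+3]$.

Since $Q\ge0$, the function $v-\psi$ is a nonnegative super-solution of the
homogeneous linear equation. At $y=0$ it equals $v$. For $s'\in[s-3,s+2]$ and
$0<l\le1$, Duhamel's formula therefore gives
\[
\int K_{l^2}(0,y)\,(v-\psi)(y,s')\,d\varrho\le v(0,s'+l^2)\le CM.
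\]
As $K_{l^2}(0,y)\ge cl^{-n}$ for $y\le2l$, we obtain
\[
\int_0^{2l}|\psi(y,s')|y^{n-1}dy\le CMl^n.
\]
On $(l/2,2l)$, $\psi$ solves a linear equation with potential $O(l^{-2})$. The
local maximum estimate gives $|\psi(l,s')|\le CM$ for $0<l\le1$ and
$s'\in[s-2,s+2]$.

For $y\ge1$ the potential is bounded. There the comparison principle yields
\[
|\psi(s')|\le e^{C(s'-s+2)}\big(P_{s'-s+2}|\psi(s-2)|+CMW\big),
\]
and \eqref{smooth} completes the proof.
\end{proof}

\begin{lem}\label{step}
Let $b>0$ be small. Suppose that $\psi_s+\cL\psi=-Q+\cE$ on $[s,s+\sigma]$ with
$\sigma\le2$, and that $|\psi|\le bW$, $|Q|\le Cy^{-\beta-2}\psi^2$ and
$|\cE|\le b^2W$ there. Then
\[
|\psi(s+\sigma)-P_\sigma\psi(s)|\le C\,b\,|\log b|^{-1}\,\Xi.
\]
\end{lem}
\begin{proof}
The difference $D$ vanishes initially and satisfies $|D|\le CbW$. For
$y\le b^{1/(2\beta+4)}$ we have $\Xi\ge c|\log b|$, so the estimate holds there.
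For larger $y$ we have $|D_s+\cL D|\le Cb^{3/2}W^2$. We conclude by comparison with
$Cb|\log b|^{-1}e^{C\sigma}\Xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
We use a discrete form of the mode selection in \cite{FK,MZ}. In the space
$X:=C([-4,0];L^2(d\varrho))\times\R$, let $x_j:=(\psi(j+\cdot),e^{-j^2})$, so that
$\norm{x_j}_X=M(j)\to0$. Define $B(v,\eta):=(\tilde v,0)$, where
$\tilde v(\sigma)=v(\sigma+1)$ for $\sigma\le-1$ and
$\tilde v(\sigma)=P_{\sigma+1}v(0)$ for $\sigma\ge-1$. Lemmata \ref{point} and
\ref{step} show that
\[
x_{j+1}=Bx_j+o(\norm{x_j}_X).
\]
For each $k$, $X$ is the direct sum of the $B$-invariant spaces
\[
X_k:=\mathrm{span}\{(e^{-\lambda_i\sigma}e_i,0)\}_{i\le k},\qquad
Y_k:=\{(v,\eta):v(0)\perp e_0,\dots,e_k\}.
\]
The spectral radius of $B$ on $Y_k$ is $e^{-\lambda_{k+1}}$. In suitable equivalent
norms, the sizes $\xi_j,\eta_j$ of the two components of $x_j$ thus satisfy
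\[
\xi_{j+1}\ge e^{-\lambda_k}\xi_j-o(\xi_j+\eta_j),\qquad
\eta_{j+1}\le e^{-\lambda_k-1/2}\eta_j+o(\xi_j+\eta_j).
\]
If $\eta_j\le K\xi_j$ for some sufficiently large $j$, this inequality persists,
and then $\eta_j/\xi_j\to0$. So either $\eta_j/\xi_j\to0$ or $\xi_j/\eta_j\to0$.
If the second alternative occurs for every $k$, then $M$ decays faster than any
exponential, and (b) follows from Lemma \ref{point}.

Otherwise, let $k$ be the least integer for which the first alternative occurs.
Then the $k$-th mode dominates $x_j$, that is,
\[
\norm{\psi-ae_k}=o(|a|),\qquad M\simeq|a|,\qquad
a(s+\sigma)/a(s)\to e^{-\lambda_k\sigma}.
\]
Since $a\to0$, we have $\lambda_k\ge0$. Since $Q\ge0$,
\[
0=\psi(0,s+1)\le P_1\psi(s)(0)+o(|a|)=e^{-\lambda_k}a+o(|a|),
\]
so $a>0$. The two lemmata now give the first and third estimates in \eqref{out}.

Let $\zeta^+$ and $\zeta^-$ be the norms of the components of $\psi$ above and
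below the $k$-th mode, divided by $\ep a$. By Lemma \ref{step},
\[
\zeta^+(s+1)\le\tfrac12\zeta^+(s)+C,\qquad\zeta^-(s)\le\tfrac12\zeta^-(s+1)+C.
\]
As $\zeta^-=O(1/\ep)=O(s)$, iteration shows that both are bounded. Applying
Lemma \ref{step} on $[s-2,s]$ together with \eqref{smooth} gives the second
estimate in \eqref{out}.
\end{proof}

\section{Blow-up rate}
Here we prove the conclusions of Theorem \ref{thm1} for solutions of finite index
$k$. We fix a small $y_0\in(0,1/2)$, depending only on $N,p,k$, such that
$1/2\le e_k\le1$ on $[0,y_0]$.

\subsection{Inner-outer matching}
Set $\bar a(s):=\int_0^1e^{-\lambda_k\sigma}a(s-\sigma)\,d\sigma$. By \eqref{out},
$\bar a=a(1+O(\ep))$ and
\[
\bar a'+\lambda_k\bar a=a(s)-e^{-\lambda_k}a(s-1)=O(\ep a).
\]
Define $\mu=\mu(s)\to0$ by $S_\mu(1)=\bar a$, and put $\ell(t):=\mu\sqrt{T-t}$.
Then $\bar a'/\bar a=(\beta-\omega(1/\mu))\mu'/\mu$. Hence \eqref{om} gives
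\begin{equation}\label{mu}
|\log\mu|\simeq1/\ep,\qquad\beta\mu'/\mu=-\lambda_k+O(\ep).
\end{equation}

\begin{prop}\label{inner}
As $s\to\infty$, we have $\psi=S_\mu e_k(1+O(\ep))$ uniformly in $0<y\le y_0$.
Moreover, $\ell^mu(\ell x,t)-\Phi(|x|)\to0$ uniformly. In particular,
$\norm u_\infty\sim(T-t)^{-m/2}\mu^{-m}$.
\end{prop}

We postpone its proof and first deduce the rates.

\begin{proof}[Proof of Theorem \ref{thm1} for finite index]
Let $\cJ:=\langle Q,e_k\rangle$. By \eqref{psi} and \eqref{Qb},
\begin{equation}\label{ode}
\norm{e_k}^2(a'+\lambda_ka)=-\cJ+o(a^2).
\end{equation}
The region $y\ge y_0$ contributes $O(a^2)$ to $\cJ$. We have
$0\le zf'(z)\le Cf(z)$ on $[0,1]$. So, for $y\le y_0$, Proposition \ref{inner}
gives $f(z)=f(Z(y/\mu))(1+O(\ep+y^2))$. Therefore
\begin{equation}\label{flux}
\cJ=\mu^{\beta+n-2}\int_0^{y_0/\mu}\xi^{\beta+n-3}f(Z(\xi))
\big(1+O(\ep+\mu^2\xi^2)\big)\,d\xi+O(a^2).
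\end{equation}

\emph{The case $n>2$.} Here $a\sim h\mu^\beta$ and
$f(Z)\sim f_2h^2\xi^{-2\beta}$. With a constant $c=c(N,p)>0$, \eqref{flux} yields
\[
\cJ\sim c\,a^{1+(n-2)/\beta}\ \text{ if }n-2<\beta,\qquad
\cJ\sim c\,a^2|\log a|\ \text{ if }n-2=\beta.
\]
If $n-2>\beta$, then \eqref{Qb}, \eqref{out} and dominated convergence give
\begin{equation}\label{Ik}
\cJ/a^2\to f_2I_k,\qquad I_k:=\int_0^\infty y^{-\beta-2}e_k^3\,d\varrho.
\end{equation}
In all three cases $\cJ=O(a^{1+\delta})$ for some $\delta>0$. If $\lambda_k>0$,
then $e^{\lambda_ks}a$ has a positive limit, which proves (i).

If $\lambda_k=0$, then $I_k>0$ by Lemma \ref{cubic}. Integrating \eqref{ode}, we
find that $1/a$ is asymptotic to a constant $c(N,p)>0$ times $s^{\beta/(n-2)}$,
$s\log s$ or $s$, respectively. This proves (iii).

\emph{The case $n=2$.} Put $L:=|\log\mu|$. By \eqref{S2} and \eqref{flux},
\[
\cJ=h\mu^\beta(1+O(L^{-1})),\qquad a=hL\mu^\beta(1+O(L^{-1})).
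\]
Also $\norm{e_k}^2=2$. Hence $-a'/a=\lambda_k+1/(2L)+O(L^{-2})$. Define the large
quantity $\Lambda$ by $a=h\Lambda e^{-\beta\Lambda}$. Then $\Lambda=L+O(L^{-1})$
and $-a'/a=(\beta-1/\Lambda)\Lambda'$. Using $\lambda_k+\beta/2=k$, we get
\[
\beta\Lambda'=\lambda_k+\frac{k}{\beta\Lambda}+O(\Lambda^{-2}).
\]
If $\lambda_k>0$, this gives first $\beta\Lambda=\lambda_ks+O(\log s)$ and then
\[
\beta\Lambda=\lambda_ks+(k/\lambda_k)\log s+\mathrm{const}+o(1),
\]
which is (ii). If $\lambda_k=0$, then $(\beta\Lambda^2)'=1+O(\Lambda^{-1})$. Thus
$\Lambda=\sqrt{s/\beta}+O(1)$, which is (iv).
\end{proof}

\subsection{Separation from the singular solution}
\begin{lem}\label{sep}
For all large $s$, we have $\psi>0$ in $0<y\le y_0$.
\end{lem}
\begin{proof}
Take a sequence $s\to\infty$, whose index we suppress, and write $a=a(s)$. Translate
$T$ to $0$ and rescale $u$ so that $s$ corresponds to $t=-1$. Let
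$H:=(-t)^ke_k(r/\sqrt{-t})$, which solves $H_t=\Delta_nH$. By \eqref{zb},
\eqref{out} and interior estimates, on $(0,1]\times[-3,-1]$,
\begin{equation}\label{resc}
|\Psi|+r|\Psi_r|+r^2|\Psi_t|\le C\min\{a,r^\beta\},\qquad
|\Psi-aH|\le C\ep a(1+|\log r|).
\end{equation}
Let $F'=f$ with $F(0)=0$. We will use the energy identity
\begin{equation}\label{en}
\frac{d}{dt}\int_0^R\Big(\frac{\Psi_r^2}2+r^{2\beta-2}F(z)\Big)r^{n-1}dr
=-\int_0^R\Psi_t^2r^{n-1}dr+R^{n-1}\Psi_r\Psi_t|_{r=R}.
\end{equation}
We claim that, along a subsequence, there are $t_*\in[-2,-1]$ and $l\to0$ such
that, for some $\alpha>0$,
\begin{equation}\label{claim}
l^mu(l\,\cdot,t_*)\to\Phi_\alpha\text{ in }C^1_{\rm loc}(0,\infty),\qquad
\Psi(\cdot,t_*)>0\text{ on }[l,y_0\sqrt{-t_*}].
\end{equation}

\emph{Step 1: proof of \eqref{claim} for $n>2$.}
Let $\rho:=a^{1/\beta}$ and $\nu:=\frac12\min\{n-2,\beta\}$. For $r\ge\rho$, the
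nonlinear term in \eqref{Psi} is at most $Ca\rho^\nu r^{-\nu-2}$. Let $v$ solve
$v_t=\Delta_nv$ for $r<1$, with $v(r,-3)=1+|\log r|$ and $v(1,t)=1$. It is bounded
for $t\ge-2$. Comparing $|\Psi-aH|$ with $Ca(\rho/r)^\nu+C\ep av$, we obtain
\begin{equation}\label{mid}
|\Psi/a-H|\le C\ep+C(\rho/r)^\nu\qquad\text{on }[\rho,1]\times[-2,-1].
\end{equation}
Thus $\Psi>0$ for $K\rho\le r\le y_0\sqrt{-t}$, where $K$ is a large constant.

A subsequence of $a^{-1}\Psi(\rho r,-\frac32+\rho^2t)$ converges in
$C^{2,1}_{\rm loc}((0,\infty)\times\R)$ to a solution $U$ of \eqref{Psi}. It
satisfies the first estimate in \eqref{resc} with $a=1$. By \eqref{mid} and
interior estimates,
\[
|U-(3/2)^k|+r|U_r|+r^2|U_t|\le Cr^{-\nu}\qquad(r\ge1,\ t\in\R).
\]
The derivative $U_t$ solves a linear equation with potential $O(r^{-\beta-2})$.
Let $\nu':=n-2-\nu/2$. Both $r^{-\nu}$ and $r^{-\nu'}$ are strict super-solutions
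of this equation for $r\ge K'$, if $K'$ is large. Given $\delta>0$, we have
$|U_t|\le Cr^{-\nu'}+\delta r^{-\nu}$ at $r=K'$ and at all large $r$. We apply the
maximum principle on bounded annuli and let the initial time tend to $-\infty$.
Letting $\delta\to0$, we get $|U_t|\le Cr^{-\nu'}$ for $r\ge K'$.

The boundary term in \eqref{en} for $U$ is therefore $O(R^{-\nu/2})$, and
\[
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\!\!\int_0^RU_t^2r^{n-1}\,dr\,dt
\le CR^{-\nu/2}.
\]
The left-hand side is nondecreasing in $R$, so it vanishes for every $R$. Hence
$U(\cdot,\tau_i)$ converges in $C^1_{\rm loc}(0,\infty)$ to a steady state, for
some sequence $\tau_i$. This steady state tends to $(3/2)^k$ at infinity, so it
corresponds to neither $0$ nor $V$. A diagonal argument gives \eqref{claim} with
$l=K\rho$.

\emph{Step 2: proof of \eqref{claim} for $n=2$.}
By \eqref{resc}, $\int_0^1r^{2\beta-1}|z|^3dr\le Ca^2$. Multiplying \eqref{Psi} by
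$r\Psi$, we get $\int_{-3}^{-2}\int_0^1\Psi_r^2r\,dr\,dt\le Ca^2$. Then \eqref{en}
with $R=1$ provides $t_*\in[-2,-1]$ such that
\begin{equation}\label{diss}
\int_0^1\Psi_t(r,t_*)^2\,r\,dr\le Ca^2.
\end{equation}
At this time, define
\[
J(r):=\int_0^r\xi^{\beta-1}f(z)\,d\xi,\qquad
J_1(r):=\int_0^rJ\,\frac{d\xi}{\xi},\qquad Y:=J+\tfrac12J_1 .
\]
They are nonnegative, and $Y\le Cr^\beta$. Integration of \eqref{Psi} gives
\begin{equation}\label{int}
r\Psi_r=J+O(ar),\qquad\Psi=J_1+O(ar).
\end{equation}
Choose $\delta_0\in(0,1)$ with $f(z)\le|z|/4$ for $|z|\le\delta_0$. Let $r_0<y_0$
be a small constant, and let $l$ be the largest $r\le r_0$ with $|z|=\delta_0$.
It exists because $z\to1$ as $r\to0$, and $l\le Ca^{1/\beta}$.

On $[l,r_0]$ we have $rJ'\le|\Psi|/4$. Hence $rY'\le Y/2+Car$, that is,
$(r^{-1/2}Y)'\le Car^{-1/2}$. The constants here do not depend on $r_0$. For small
$r_0$ and large $s$, \eqref{resc} and \eqref{int} give $Y(r_0)\ge a/8$. Integrating
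from $r$ to $r_0$, we obtain
\begin{equation}\label{Y}
Y(r)\ge\frac a{16}\Big(\frac r{r_0}\Big)^{1/2}\ge\frac{ar}{16r_0}\qquad(l\le r\le r_0).
\end{equation}
In particular, $a\le Cl^{\beta-1/2}$. After rescaling by $l$, the integral in
\eqref{diss} is at most $Ca^2l^{2-2\beta}\le Cl\to0$. So a subsequence of
$l^mu(l\,\cdot,t_*)$ converges to a steady state with $|z(1)|=\delta_0$. It must be
some $\Phi_\alpha$, and hence $\Psi(l)>0$.

Suppose that $\Psi$ has a first zero $r\in(l,r_0]$. Then $\Psi_r(r)\le0$, and
\eqref{int} gives $Y(r)\le Car$. This contradicts \eqref{Y} for small $r_0$.
Positivity on $[r_0,y_0\sqrt{-t_*}]$ follows from \eqref{resc}.

\emph{Step 3: conclusion.}
Let $\eta>0$ be small and $t':=t_*+\eta^2l^2$. By \eqref{claim}, Proposition
\ref{known} (i) and dominated convergence, $\limsup\cI(0,t';t_*)\le C\eta^{2m}$.
Fix $\eta$ small and take one sufficiently late member of the sequence.
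Proposition \ref{known} (iii) and the gradient bound then give
\[
u\le V/2\qquad\text{on the curve }r=\sqrt{t'-t},\quad t_*\le t<t'.
\]
Furthermore, $u<V$ on $[\eta l,y_0\sqrt{-t_*}]\times\{t_*\}$ by \eqref{claim}, and
on $r=y_0\sqrt{-t}$ by \eqref{out}. Since $u$ is bounded before time $0$, we also
have $u<V$ near $r=0$. The maximum principle in
\[
\big\{\sqrt{(t'-t)_+}<r<y_0\sqrt{-t},\ t_*<t<0\big\}
\]
shows that $u<V$ there. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{inner}}
Following \cite{KO}, we trap $\psi$ between the leading profile plus and minus a
correction. Put $\theta:=\psi/(S_\mu e_k)$ on $(0,y_0]$. It is positive by Lemma
\ref{sep}, and it extends continuously with $\theta(0,s)=1$. By \eqref{out} and
\eqref{om}, $\theta(y_0,s)=1+O(\ep)$.

Below, $Z$ and $\omega$ are evaluated at $y/\mu$. We use
$\Delta_nS_\mu=y^{-2}g(Z)S_\mu$ and $\partial_sS_\mu=(\beta-\omega)S_\mu\mu'/\mu$.
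A direct computation gives
\begin{equation}\label{theta}
\theta_s-\Delta_n\theta-b\,\theta_y
+\frac{\theta}{y^2}\big(g(\theta Ze_k)-g(Ze_k)\big)=-\mathcal R\,\theta,
\end{equation}
where
\begin{align*}
b&:=\frac{2\omega}y+\frac{2e_k'}{e_k}-\frac y2\ \ge-Cy,\\
\mathcal R&:=\frac{\mu'}\mu(\beta-\omega)+\lambda_k+\frac\omega2
-\frac{2\omega e_k'}{ye_k}+\frac{g(Ze_k)-g(Z)}{y^2}.
\end{align*}
By \eqref{om} and \eqref{mu}, $|\mathcal R|\le C/\log(2+y/\mu)\le C\ep/y$. For the
last inequality, consider $y\ge\sqrt\mu$ and $y\le\sqrt\mu$ separately. Since $g$
is nondecreasing, the fourth term in \eqref{theta} has the sign of $\theta-1$, or
vanishes.

For large $s_1$, define
\[
\Theta:=\kappa(s)(2y_0-y),\qquad\kappa(s):=K|\log\mu|^{-1}+K_1e^{s_1-s}.
\]
Then $|\kappa'|\le\kappa$. If $y_0$ is small,
\[
\Theta_s-\Delta_n\Theta-b\,\Theta_y\ge\kappa\Big(\frac{n-1}y-2y_0-Cy\Big)
\ge\frac\kappa{2y}.
\]
Take $K$ and $s_1$ so large that this exceeds $|\mathcal R|(1+\Theta)$ and that
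$|\theta-1|<\Theta$ at $y=y_0$. Then take $K_1$ so that $|\theta-1|<\Theta$ at
$s=s_1$. A first point where $\theta=1\pm\Theta$ would be interior, and it would
contradict \eqref{theta}. Hence $|\theta-1|\le\Theta$. Since $e^{-s}=O(\ep)$, the
first assertion follows.

By \eqref{mu}, $\ell$ decreases near $T$. So $\bar u:=\Phi_{(c\ell)^{-m}}$ is a
super-solution of \eqref{eq} for every $c\in(0,1)$. As $\omega\le1$ at large
arguments, for small $c$ we have
\[
S_{c\mu}(y_0)\le c^{\beta-1}S_\mu(y_0)\le\psi(y_0,s).
\]
This means that $u\le\bar u$ at $y=y_0$. By Lemma \ref{sep}, the same holds on
$\{y\le y_0\}$ at a fixed late time, once $c$ is small enough. Thus
$u\le(c\ell)^{-m}$ in $\{y\le y_0\}$ from then on.

By interior estimates, the functions $\ell^mu(\ell x,t)$ are locally
equicontinuous. By the first assertion, they converge to $\Phi$ for $x\ne0$. They
lie below $V$ for $|x|\le y_0/\mu$. For larger $|x|$ they are $O(\mu^m)$, by
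Proposition \ref{known} (i). The convergence is therefore uniform. \qed

\section{Existence and finiteness of the index}
\subsection{Proof of Theorem \ref{thm2}}
We use topological shooting, as in \cite{HV}. Take $T=1$ and $\psi:=y^\beta z$
without a cut-off, so that $\cE=0$. Let $y_0$ be as in Section 4 and
$E:=\mathrm{span}\{e_0,\dots,e_{k-1}\}$. As long as $|z|\le1$,
\[
\Big|z_s-z_{yy}-\Big(\frac{n+2\beta-1}y-\frac y2\Big)z_y\Big|\le\frac{C|z|}{y^2}.
\]
Hence there are $C_1,R_1$ such that $\bar z:=\frac12e^{-C_1/y^2}$ is a barrier for
$|z|$ in $y\ge R_1$. We choose $K$ large, then $\delta$ small, and then $a_0$
small. The symbol $o(1)$ refers to $a_0\to0$.

\emph{Step 1: one time step.} Suppose that at $s=j$,
\begin{gather}
\psi=a_j(e_k+\delta\xi_j+\delta\zeta_j),\quad0<a_j\le2a_0,\quad
\xi_j\in E,\quad\zeta_j\perp e_0,\dots,e_k,\quad\norm{\zeta_j}\le1,\label{H1}\\
|\psi|\le Ka_jW,\qquad|\psi-a_je_k|\le K\delta a_j\Xi,\label{H2}\\
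\psi>0\ \text{ for }0<y\le y_0,\qquad|z|\le\bar z\ \text{ for }y\ge y_0,\label{H3}
\end{gather}
and that $\norm{\xi_j}\le1$. We claim that $u$ exists up to $s=j+2$, that
\eqref{H1}--\eqref{H3} hold there, and that
\begin{equation}\label{rec}
\xi_{j+2}=e^{2\lambda_k}P_2\xi_j+o(1),\qquad ca_j\le a_{j+2}\le a_j-ca_j^2.
\end{equation}

Consider the maximal interval in $[j,j+2]$ on which $u$ exists, $\psi(y_0,\cdot)>0$
and $\inf z>-1$. On it, $\psi>0$ for $y\le y_0$, by the maximum principle. Thus
$|\psi|$ is a sub-solution of $\partial_s+\cL-C$, and
\begin{equation}\label{sub}
|\psi(j+\sigma)|\le e^{C\sigma}P_\sigma|\psi(j)|\le CKa_jW.
\end{equation}
Lemma \ref{step} and \eqref{H2} give
\begin{equation}\label{lin}
\psi(j+\sigma)=P_\sigma\psi(j)+o(a_j)\Xi
=e^{-\lambda_k\sigma}a_je_k+O(K\delta a_j)\Xi.
\end{equation}
So $\psi(y_0,\cdot)\ge ca_j$. By comparison, $u$ stays below some $\Phi_\alpha$ in
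$\{y\le y_0\}$. The bound $|z|\le\bar z$ follows from \eqref{sub} on $[y_0,R_1]$,
and from the maximum principle for $y\ge R_1$. Therefore the interval is all of
$[j,j+2]$, and \eqref{H3} persists.

Projecting the first identity in \eqref{lin}, we obtain the formula for
$\xi_{j+2}$, together with
\[
a_{j+2}=(e^{-2\lambda_k}+o(1))a_j,\qquad\norm{\zeta_{j+2}}\le e^{-2}+o(1).
\]
Now apply \eqref{smooth} to the first relations in \eqref{sub} and \eqref{lin} with
$\sigma=2$. This gives \eqref{H2} at $j+2$, with a constant independent of $K$ and
$\delta$. We take this constant as $K$.

It remains to prove the upper bound on $a_{j+2}$ when $\lambda_k=0$. We argue with
Fatou's lemma, as in \cite{KO}. As $\delta,a_0\to0$, \eqref{lin} shows that
$Q/a_j^2\to f_2y^{-\beta-2}e_k^2$ pointwise, uniformly in $\sigma\in[0,2]$. Use
Fatou's lemma on $(0,y_0)$ and dominated convergence on $(y_0,\infty)$. We get
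\[
\liminf a_j^{-2}\langle Q,e_k\rangle\ge f_2I_k\in(0,\infty],
\]
by Lemma \ref{cubic}. Since $\frac d{ds}\langle\psi,e_k\rangle=-\langle
Q,e_k\rangle$, the claim follows.

\emph{Step 2: shooting.} For $d\in E$ with $\norm d\le1$, set
\[
\psi(y,0):=\min\{y^\beta,\ a_0(e_k+\delta d)\}\,\chi(y/|\log a_0|).
\]
The corresponding $u_0$ is nonnegative, vanishes near $0$, and depends continuously
on $d$ in $L^\infty$. It satisfies \eqref{H2}, \eqref{H3} and
$\psi(\cdot,0)=a_0(e_k+\delta d)+o(a_0)\Xi$. The last error is absorbed in
\eqref{lin}. So Step 1 applies with $\xi_0:=d$, except that the first step only
gives $a_2\le2a_0$. It can be repeated as long as $\norm{\xi_j}\le1$.

Suppose that for every $d$ some $\xi_j$ leaves the closed unit ball of $E$. Join
$\xi_0,\xi_2,\dots$ by line segments. The operator $e^{2\lambda_k}P_2$ is symmetric
on $E$, with eigenvalues at least $e^2$. By \eqref{rec}, the polygon crosses the
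unit sphere transversally and outwards whenever it meets it. Its exit point thus
depends continuously on $d$, and it equals $d$ if $\norm d=1$. This is a retraction
of the ball onto the sphere, which is impossible.

Hence, for some $d$, \eqref{H1}--\eqref{rec} hold for all even $j\ge2$, with
$\norm{\xi_j}\le1$. Then $u$ exists on $[0,1)$, and $a_j\to0$. By \eqref{sub},
$z\to0$ locally uniformly in $y>0$, so $u$ blows up in type II at $T=1$. The
cut-off of Section 3 changes $\psi$ by $O(e^{-s^2})$ in $L^2(d\varrho)$. Since
$a_{j+2}\ge ca_j$, the index is finite. By \eqref{H1}, it equals $k$. \qed

\subsection{Finiteness of the index}
We first find a boundary point for an intersection argument. The use of backward
uniqueness here is modeled on \cite{MS}.

\begin{lem}\label{bdry}
There is $r_1>0$ with $\liminf_{t\to T}|u(r_1,t)-V(r_1)|>0$.
\end{lem}
\begin{proof}
If $\Omega$ is a ball, take its radius. Let $\Omega=\R^N$, and suppose that the
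lower limit vanishes for every $r_1>0$. Since $u$ is a super-solution of the heat
equation, we obtain $e^{(T-t)\Delta}u(t)\le V$. Combined with the gradient bound,
this shows that $(T-t)^{m/2}u\to0$ as $t\to T$, uniformly for $|x|\ge1$.

By Proposition \ref{known} (iv), $u$ is bounded in $\{|x|\ge2\}\times[T/2,T)$. It
extends to $t=T$, where it equals $V$. The theorem of \cite{ESS} states that a
bounded solution of $|v_t-\Delta v|\le C|v|$ outside a ball, which vanishes at the
final time, vanishes identically. So $u(\cdot,t)=V$ for large $|x|$ and $T/2<t<T$.
This is impossible, because $u(\cdot,t)$ is bounded and real analytic.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm1}]
We must exclude case (b) of Proposition \ref{outer}. As in \cite{Mat,Miz11}, we
count intersections with special solutions. We use the zero number theorem
\cite{An,CP}. For the difference of two radial solutions that does not vanish on
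the lateral boundary, the number of zeros is finite and nonincreasing, and it drops
at each multiple zero.

By Lemma \ref{bdry}, there is $t_1<T$ such that $|u-V|(r_1,t)\ge c$ on $[t_1,T)$
and all zeros of $u(\cdot,t_1)-V$ in $(0,r_1]$ are simple. Let $k_0$ be their
number. Take a solution $\tilde u$ from Theorem \ref{thm2} with index $k>k_0$, and
set
\[
u^\nu(r,t):=\nu^m\tilde u\big(\nu r,\,1-\nu^2(T-t)\big).
\]
By Lemma \ref{local}, $u^\nu\to V$ as $\nu\to0$, uniformly on
$\{r_1\}\times[t_1,T)$. The convergence also holds in $C^1_{\rm loc}(0,\infty)$ at
each fixed time.

Choose $\sigma>0$ so small that $V$ and $e^{\sigma\Delta}V$ both exceed
$\norm{u(t_1)}_\infty+1$ in $B_{\sqrt\sigma}$. Since
$u^\nu(t_1)\ge e^{\sigma\Delta}u^\nu(t_1-\sigma)$, we have $u^\nu(t_1)>u(t_1)$ in
this ball for small $\nu$. Fix a small $\nu$. Then $u-u^\nu$ has exactly $k_0$
zeros in $[0,r_1]$ at time $t_1$, and it does not vanish at $r=r_1$ afterwards. It
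therefore has at most $k_0$ zeros for all $t\in[t_1,T)$.

Now suppose that $u$ has infinite index. Let $a^\nu$ be the amplitude of $u^\nu$,
which decays at most exponentially. By Proposition \ref{outer},
\[
y^\beta(u-u^\nu)/V=a^\nu(s)\big(e_k+o(1)\big)\qquad\text{as }s\to\infty,
\]
locally uniformly in $y>0$. So $u-u^\nu$ has at least $k>k_0$ zeros in $[0,r_1]$
for $t$ close to $T$. This contradiction completes the proof.
\end{proof}

\appendix
\section{A cubic integral of Laguerre polynomials}
Laguerre polynomials also enter the analysis of resonant exponents in \cite{PQ},
in the study of self-similar profiles. We prove directly the sign property that we
need.

\begin{lem}\label{cubic}
Let $\beta=2k$, and let $I_k$ be as in \eqref{Ik}. Then $0<I_k<\infty$ if
$n-2>\beta$, and $I_k=+\infty$ otherwise.
\end{lem}
\begin{proof}
Put $\alpha=n/2-1$ and $\nu=\alpha-k$. Up to a positive factor,
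\[
I_k=\int_0^\infty x^{\nu-1}e^{-x}L_k^{(\alpha)}(x)^3\,dx .
\]
This diverges to $+\infty$ if $\nu\le0$. Let $\nu>0$. We use the generating function
$\sum_jL_j^{(\alpha)}(x)\xi^j=(1-\xi)^{-\alpha-1}e^{-x\xi/(1-\xi)}$. It shows that
the integral is the coefficient of $(\xi_1\xi_2\xi_3)^k$ in
\[
\Gamma(\nu)\,(1-D)^{-\nu}\prod_{i=1}^3(1-\xi_i)^{-k-1},\qquad
D:=\xi_1\xi_2(1-\xi_3)+\xi_2\xi_3(1-\xi_1)+\xi_1\xi_3.
\]
Expanding $(1-D)^{-\nu}$, we obtain a sum of positive multiples of
\[
(\xi_1\xi_2)^i(\xi_2\xi_3)^j(\xi_1\xi_3)^l
(1-\xi_1)^{j-k-1}(1-\xi_2)^{-k-1}(1-\xi_3)^{i-k-1}.
\]
Only the terms with $i+j\le k$ contribute, and their Taylor coefficients are
nonnegative. The term $i=j=l=0$ contributes a positive amount.
\end{proof}

\section{List of symbols}
\begin{tabular}{|c|l|}
\hline
Symbol&Meaning\\\hline
$m,\ n,\ \beta$&$2/(p-1)$, $N-2\gamma$, $\gamma-m$\\
$V,\ \Phi_\alpha$&singular and regular steady states\\
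$z,\ \Psi,\ \psi$&$1-u/V$, $r^\beta z$, and the cut-off of $y^\beta z$\\
$Z,\ S$&the functions $z$ and $\Psi$ for $u=\Phi$\\
$\lambda_k,\ e_k,\ P_\sigma$&eigenvalues, eigenfunctions and semigroup of $\cL$\\
$W,\ \Xi$&the weights $e^{y^2/32}$ and $3W^2-\log y$\\
$a,\ \ep,\ \mu$&outer amplitude, $1/|\log a|$, and inner scale\\\hline
\end{tabular}

{\small
\begin{thebibliography}{99}
\bibitem{An} S.~Angenent, The zero set of a solution of a parabolic equation,
J. Reine Angew. Math. 390 (1988).
\bibitem{CP} X.-Y.~Chen, P.~Pol\'a\v cik, Asymptotic periodicity of positive
solutions of reaction diffusion equations on a ball, J. Reine Angew. Math. 472 (1996).
\bibitem{Col} C.~Collot, Nonradial type II blow up for the energy-supercritical
semilinear heat equation, Anal. PDE 10 (2017).
\bibitem{ESS} L.~Escauriaza, G.~Seregin, V.~\v Sver\'ak, Backward uniqueness for
parabolic equations, Arch. Ration. Mech. Anal. 169 (2003).
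\bibitem{FK} S.~Filippas, R.~V.~Kohn, Refined asymptotics for the blowup of
$u_t-\Delta u=u^p$, Comm. Pure Appl. Math. 45 (1992).
\bibitem{GK87} Y.~Giga, R.~V.~Kohn, Characterizing blowup using similarity
variables, Indiana Univ. Math. J. 36 (1987).
\bibitem{GK89} Y.~Giga, R.~V.~Kohn, Nondegeneracy of blowup for semilinear heat
equations, Comm. Pure Appl. Math. 42 (1989).
\bibitem{GNW} C.~Gui, W.-M.~Ni, X.~Wang, On the stability and instability of
positive steady states of a semilinear heat equation in $\R^n$, Comm. Pure Appl.
Math. 45 (1992).
\bibitem{GS} J.-S.~Guo, Ph.~Souplet, No touchdown at zero points of the
permittivity profile for the MEMS problem, SIAM J. Math. Anal. 47 (2015).
\bibitem{HV} M.~A.~Herrero, J.~J.~L.~Vel\'azquez, Explosion de solutions
d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris
S\'er. I Math. 319 (1994).
\bibitem{HQSW} T.~Y.~Hou, X.~Qin, P.~Song, Z.~Wang, On the stability of type II
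blowup for the Keller--Segel system in high dimensions, arXiv:2609.16467.
\bibitem{JL} D.~D.~Joseph, T.~S.~Lundgren, Quasilinear Dirichlet problems driven
by positive sources, Arch. Rational Mech. Anal. 49 (1972/73).
\bibitem{KO} K.~Kumagai, Y.~Oka, Large-time behavior and grow-up rates of
inhomogeneous semilinear heat equations, arXiv:2608.04440.
\bibitem{Mat} H.~Matano, Blow-up in nonlinear heat equations with supercritical
power nonlinearity, Contemp. Math. 446 (2007).
\bibitem{MM04} H.~Matano, F.~Merle, On nonexistence of type II blowup for a
supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004).
\bibitem{MM09} H.~Matano, F.~Merle, Classification of type I and type II behaviors
for a supercritical nonlinear heat equation, J. Funct. Anal. 256 (2009).
\bibitem{MZ} F.~Merle, H.~Zaag, Optimal estimates for blowup rate and behavior for
nonlinear heat equations, Comm. Pure Appl. Math. 51 (1998).
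\bibitem{Miz04} N.~Mizoguchi, Type-II blowup for a semilinear heat equation,
Adv. Differential Equations 9 (2004).
\bibitem{Miz07} N.~Mizoguchi, Rate of type II blowup for a semilinear heat
equation, Math. Ann. 339 (2007).
\bibitem{Miz11} N.~Mizoguchi, Blow-up rate of type II and the braid group theory,
Trans. Amer. Math. Soc. 363 (2011).
\bibitem{MS} N.~Mizoguchi, Ph.~Souplet, Optimal condition for blow-up of the
critical $L^q$ norm for the semilinear heat equation, Adv. Math. 355 (2019).
\bibitem{MuS} A.~Mukai, Y.~Seki, Refined construction of type II blow-up solutions
for semilinear heat equations with Joseph--Lundgren supercritical nonlinearity,
Discrete Contin. Dyn. Syst. 41 (2021).
\bibitem{PQ} P.~Pol\'a\v cik, P.~Quittner, On the multiplicity of self-similar
solutions of the semilinear heat equation, Nonlinear Anal. 191 (2020).
\bibitem{QS26} P.~Quittner, Ph.~Souplet, Oscillatory blow-up and gradient
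estimates for semilinear heat equations, arXiv:2608.14257.
\bibitem{Se18} Y.~Seki, Type II blow-up mechanisms in a semilinear heat equation
with critical Joseph--Lundgren exponent, J. Funct. Anal. 275 (2018).
\bibitem{Se20} Y.~Seki, Type II blow-up mechanisms in a semilinear heat equation
with Lepin exponent, J. Differential Equations 268 (2020).
\end{thebibliography}}
\end{document}
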